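\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\renewcommand\AA{\mathbb{A}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\Gm{\mathbb{G}_{\mathrm{m}}}
\newcommand\Af{\mathbf{A}_{\mathrm{f}}}
\newcommand\Qbar{{\overline{\QQ}}}
\newcommand\OO{\mathcal{O}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\E{\mathcal{E}}
\newcommand\LL{\mathcal{L}}
\newcommand\T{\mathcal{T}}
\newcommand\mm{\mathbf{m}}
\newcommand\ff{\mathfrak{f}}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Cl{Cl}
\DeclareMathOperator\Cor{Cor}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\disc{disc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
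\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{terminology}{Terminology}
\numberwithin{equation}{section}

\begin{document}

\title[Pairs of quadratic polynomials represented by norms]
{Strong approximation for pairs of quadratic polynomials represented by norms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $P_1,P_2$ be coprime, separable, monic quadratic polynomials over
  $\QQ$, and let $K_1,K_2$ be quadratic fields. We prove unconditionally
  that the Brauer--Manin obstruction controls strong approximation for the
  system $P_i(t)=N_{K_i/\QQ}(\zeta_i)$, $i=1,2$, along each non-compact real
  component. The same holds for two equations that are conjugate over a
  quadratic field. By descent, we answer a question of Colliot-Th\'el\`ene
  and Harari for a class of affine Ch\^atelet surfaces of degree four. We
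  also obtain strong approximation for the representation of four shifts
  $t+h_1,\dots,t+h_4$ by an irreducible binary quadratic form.
\end{abstract}

\subjclass[2020]{14G12 (11D57, 11E25, 11N36)}

\maketitle

\tableofcontents

\section{Introduction}

Let $P_1(t)$ and $P_2(t)$ be monic quadratic polynomials over $\QQ$, and let
$K_1$ and $K_2$ be quadratic fields. Are there integers $t$ for which
$P_1(t)$ is a norm from $K_1$ and $P_2(t)$ is a norm from $K_2$? We allow the
two conditions to be conjugate, and so we consider the equation
\begin{equation}\label{eq:X}
  P(t)=N_{K/L}(\zeta),\qquad (t,\zeta)\in\QQ\times K.
\end{equation}
Here $L$ is a quadratic \'etale $\QQ$-algebra with involution
$\alpha\mapsto\alpha'$, the $L$-algebra $K$ is quadratic and \'etale, and
$P(t)\in L[t]$ is monic of degree two. We always assume that
$P(t)P'(t)\in\QQ[t]$ is separable. The opening question is the case
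$L=\QQ\times\QQ$.

Equation~\eqref{eq:X} defines a smooth intersection of two quadrics
$X\subset\AA^5_\QQ$. Its projection to the $t$-line has four degenerate
geometric fibres, and the other fibres are torsors under a torus. It is a
close relative of the affine Ch\^atelet surfaces
\begin{equation}\label{eq:Y}
  R(t)=y^2-az^2
\end{equation}
with $\deg R=4$. Rational points on these surfaces are understood through the
work of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD}.

Much less is known about integral points. For $\deg R=2$, the
surface~\eqref{eq:Y} is a homogeneous space of a spin group, and it is
treated by Colliot-Th\'el\`ene and Xu \cite{CTX}; see \cite{FI78} for an
approach by sieves. Colliot-Th\'el\`ene and Harari \cite{CTH} asked for the
integral Hasse principle and strong approximation when $\deg R\ge3$. There are
results under Schinzel's hypothesis \cite{Gun}, \cite{Mit}, and constructions
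of infinitely many integral points for many particular polynomials \cite{GA}.
Derenthal and Wei \cite{DW} proved strong approximation with Brauer--Manin
obstruction for certain norm equations with two degenerate fibres, or with
several variables $t$. They also showed that bounded real components must be
left out.

For three linear conditions, Hooley \cite{Hoo} answered a question of
Littlewood by showing that any three shifts $t+h_1,t+h_2,t+h_3$ are
infinitely often all sums of two squares. Variants are due to Br\"udern and
Dietmann \cite{BD} and, with congruence conditions on $t$, to Kimmel and
Kuperberg \cite{KK}. According to \cite{Fre}, only special patterns of four
or more shifts have been treated in the literature; see for instance
\cite{CM}.

\medskip

Our main result settles strong approximation for~\eqref{eq:X}. It needs no
unproved hypothesis, and the roots of $P(t)$ need not be rational. The terms
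in its statement are explained at the end of the introduction.

\begin{theorem}\label{thm:main}
  The variety $X\subset\AA^5_\QQ$ defined by~\eqref{eq:X} satisfies strong
  approximation with algebraic Brauer--Manin obstruction along every
  non-compact connected component of $X(\RR)$.
\end{theorem}

If $P_1$ and $P_2$ are irreducible and one only wants to approximate $t$,
then there is no obstruction at all (Corollary~\ref{cor:irreducible}). For
example, given distinct positive integers $a$ and $b$, there are infinitely
many $t\in\ZZ$ such that $t^2+a$ and $t^2+b$ are both sums of two squares,
unless a congruence forbids it.

The proof runs as follows. Each of the two quadric surfaces in~\eqref{eq:X}
is ruled by parabolas, on which $t$ is a quadratic function of the parameter.
Such parabolas already occur in the proofs for three shifts \cite{Hoo},
\cite{KK}. Matching the values of $t$ on two parabolas gives a Pell equation.
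We let both parabolas depend on a ratio of primes $\ell_1/\ell_2$, in such a
way that the real quadratic field of the Pell equation stays fixed. The
half-dimensional sieve makes the equation soluble. This introduces the
denominator $\ell_1\ell_2$ in $t$, which we remove with a unit that is
essentially a primitive root modulo both primes. Primitive roots are used in
a similar way by Cooke and Weinberger \cite{CW}, under the generalized
Riemann hypothesis. We have many real quadratic fields to choose from, so the
method of Gupta and Murty \cite{GM} and Heath-Brown \cite{HB} can replace that
hypothesis. For a different approach to pencils of Pell equations, see
Harpaz \cite{Har}.

Descent leads from Theorem~\ref{thm:main} to a positive answer to the question
of Colliot-Th\'el\`ene and Harari for a class of irreducible quartics:

\begin{theorem}\label{thm:chatelet}
  Let $a\in\ZZ$ be a non-square. Let $R(t)\in\ZZ[t]$ be a monic irreducible
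  quartic that factors as $P(t)P'(t)$, with $P(t)$ monic, over a quadratic
  field $L$. Assume that $a$ is a square in $\QQ_p$ for every prime $p$ that
  divides $2a\Res(P,P')$ and splits in $L$. Then the surface~\eqref{eq:Y}
  satisfies strong approximation with algebraic Brauer--Manin obstruction
  along every non-compact real component.
\end{theorem}

This applies, for instance, to $t^4-m=y^2+z^2$ for every squarefree integer
$m\not\equiv1\pmod 8$.

At the other extreme, when all four roots are rational, we obtain a
local-global principle for binary quadratic forms. Their class numbers play
no role.

\begin{theorem}\label{thm:shifts}
  Let $f_1=f_2$ and $f_3=f_4$ be irreducible integral binary quadratic forms
  that are not negative definite, and let $h_1,\dots,h_4$ be distinct
  integers. For any $t_0$, the integer solutions of
  \begin{equation}\label{eq:Z}
    t+h_j=f_j(u_j,v_j),\qquad j=1,\dots,4,
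  \end{equation}
  with $t>t_0$ are dense in the product, over all primes $p$, of the sets of
  solutions in $\ZZ_p$.
\end{theorem}

Thus the analogue of the qualitative $k$-tuples conjecture of Freiberg,
Kurlberg and Rosenzweig \cite{FKR} holds for $k=4$, for every such form and in
every locally admissible arithmetic progression.

The method has two limits. The parabolas exist over $\QQ$ because $P(t)$ is
monic, so we do not treat arbitrary leading coefficients, nor arbitrary
quartics in~\eqref{eq:Y}. Also, our points come from powers of units, so we
obtain no lower bound of the expected order for their number.

Sections~\ref{sec:conics} and~\ref{sec:sieve} contain the algebraic and the
analytic input. In Section~\ref{sec:main}, we prove a more precise form of
Theorem~\ref{thm:main} in which the relevant Brauer classes are explicit
(Theorem~\ref{thm:explicit}). Theorems~\ref{thm:chatelet}
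and~\ref{thm:shifts} are deduced in Section~\ref{sec:applications}. In
Section~\ref{sec:example}, one of these classes obstructs the integral Hasse
principle.

\begin{terminology}
  Let $Z$ be a smooth variety over $\QQ$, and let $\Br_1(Z)$ be the kernel of
  $\Br(Z)\to\Br(Z_\Qbar)$. Write $\Af$ for the finite adeles of $\QQ$. Given
  a connected component $C$ of $Z(\RR)$, we say that \emph{strong
  approximation with algebraic Brauer--Manin obstruction holds along $C$} if
  $Z(\QQ)\cap C$ is dense in the projection to $Z(\Af)$ of the set of points
  of $C\times Z(\Af)$ that are orthogonal to $\Br_1(Z)$ under the
  Brauer--Manin pairing. If $Z$ is affine, a compact component carries only
  finitely many integral points, which is why such components are excluded.

  For a finite set $\Sigma$ of primes, $\ZZ_\Sigma$ is the ring of rational
  numbers that are integral outside $\Sigma$. We write $(\,,)_w$ for the
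  Hilbert symbol at a place $w$, and $\omega(r)$ for the number of primes
  dividing $r$.
\end{terminology}

\section{Integral points on affine conics}\label{sec:conics}

Let $q$ be an irreducible binary quadratic form over $\QQ$ with splitting
field $F$. We identify $G=\SO(q)$ with the norm one torus of $F/\QQ$. Let
$\Sigma$ be a finite set of primes, containing $2$, outside which $q$ has
integral coefficients and unit discriminant.

We recall the local theory at $p\notin\Sigma$. If $p$ splits in $F$, then $q$
is equivalent to $uv$ over $\ZZ_p$. If $p$ is inert, then $q$ represents the
elements of even valuation, and $q(z)\in\ZZ_p$ implies $z\in\ZZ_p^2$. In that
case $G(\FF_p)$ is cyclic of order $p+1$, and it acts transitively on the
solutions of $q(z)=N$ in $\FF_p^2$ for each $N\ne0$.

The first lemma is a familiar application of class field theory. It says that
the class group causes no trouble if $N$ has enough split prime factors.

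\begin{lemma}\label{lem:class}
  For $p\in\Sigma$, let $U_p\subset G(\QQ_p)$ be a compact open subgroup. Let
  $E$ be either $\QQ$ or a quadratic field that ramifies at a prime outside
  $\Sigma$. There is a finite set $\Pi$ of primes, split completely in $FE$
  and larger than any given bound, with the following property.

  Let $N\in\ZZ_\Sigma$ be non-zero, divisible by all primes in $\Pi$, and
  represented by $q$ over $\QQ$. For $p\in\Sigma$, let $z_p\in\QQ_p^2$ satisfy
  $q(z_p)=N$. Then there is $z\in\ZZ_\Sigma^2$ with $q(z)=N$ and $z\in U_pz_p$
  for all $p\in\Sigma$.
\end{lemma}

\begin{proof}
  Put $U_p=G(\ZZ_p)$ for $p\notin\Sigma$, and let
  $\Cl=G(\Af)/G(\QQ)\prod_pU_p$. By Hilbert's Theorem~90, the map
  $\alpha\mapsto\alpha/\overline\alpha$ sends the finite ideles of $F$ onto
  $G(\Af)$. Hence $\Cl$ is the Galois group of a finite abelian extension
  $F_U/F$, and $F_U/\QQ$ is unramified outside $\Sigma$. In particular,
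  $F_U\cap E=\QQ$.

  By Chebotarev's theorem, each $c\in\Cl$ is the class of a prime of $F$
  lying over a large prime $p_c$ that splits completely in $FE$. We take the
  $p_c$ distinct, and let $\Pi$ be the set of them. In suitable coordinates
  over $\ZZ_{p_c}$, we have $q=uv$, and $c$ is represented by the element
  $(u,v)\mapsto(p_cu,v/p_c)$ of $G(\QQ_{p_c})$.

  Let $z_0\in\QQ^2$ satisfy $q(z_0)=N$. For $p\notin\Sigma$, choose
  $z_p\in\ZZ_p^2$ with $q(z_p)=N$, taking $z_p=z_0$ for almost all $p$ and
  $z_p=(N/p,p)$ for $p\in\Pi$. Then $(z_p)=gz_0$ for a unique $g\in G(\Af)$.
  Let $c^{-1}$ be its class. Replacing $z_{p_c}$ by $(N,1)$ preserves
  integrality and makes this class trivial. Now $g=ug_0$ with
  $u\in\prod_pU_p$ and $g_0\in G(\QQ)$, and $z=g_0z_0$ is as required.
\end{proof}

The second lemma adapts the argument of \cite{GM} and \cite{HB} to units.

\begin{lemma}\label{lem:artin}
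  Let $0<\eta<1$, and let $k>1/\eta$ be an integer. Let $F_1,\dots,F_n$ be
  distinct real quadratic fields, with units $\epsilon_j\in F_j$ of norm $1$
  and infinite order. Let $\LL$ be a set of primes $\ell\in(B,2B]$, inert in
  every $F_j$, such that $(\ell+1)/2$ has no prime factor below $B^\eta$. Let
  $\E_j$ be the set of $\ell\in\LL$ such that $(\ell+1)/2$ does not divide the
  order of $\epsilon_j$ modulo $\ell$. Then, as $B\to\infty$,
  \begin{equation*}
    \sum_{j=1}^n|\E_j|\le k^2|\LL|+O(B^{1-\eta^2}).
  \end{equation*}
\end{lemma}

\begin{proof}
  The Galois group of $F_1\cdots F_n$ acts on the $\epsilon_j$ through
  distinct characters, so they are multiplicatively independent. Reduce them
  modulo a prime of $F_1\cdots F_n$ above $\ell$. If $\ell\in\E_j$, then
  $\epsilon_j^{(\ell+1)/r}\equiv1$ for some prime $r$ dividing $(\ell+1)/2$.
  For large $B$, there are at most $k$ such primes $r$.

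  Suppose that $\ell$ lies in more than $k^2$ of the sets $\E_j$. Then $k$ of
  the units share the same $r$, so their reductions generate a group of order
  at most $T=3B^{1-\eta}$. By the pigeonhole principle, some monomial
  $\epsilon\ne1$ in these units, with exponents bounded by $T^{1/k}$ in
  absolute value, reduces to $1$. There are $O(T)$ such monomials in all. For
  each of them, the norm of $\epsilon-1$ is a non-zero integer with
  $O(T^{1/k})$ prime factors. Hence there are
  $O(T^{1+1/k})=O(B^{1-\eta^2})$ such primes $\ell$.
\end{proof}

\section{Binary quadratic forms at prime arguments}\label{sec:sieve}

In this section, we fix a finite Galois extension $H/\QQ$ and a finite set $S$
of primes that contains the primes ramified in $H$ and those below $20$. Our
aim is the following result. It is essential for the application that $\eta$
and $\gamma$ do not depend on $W$, $F$ or $Q$.

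\begin{prop}\label{prop:sieve}
  There are $\eta,\gamma\in(0,1)$, depending only on $H$ and $S$, for which
  the following holds.

  Let $W$ be a positive squarefree integer with no prime factor in $S$, and
  let $a_1,a_2$ be prime to $W$. Call a prime \emph{free} if it is outside $S$
  and does not divide $W$. Let $F$ be a quadratic field. Let $Q$ be a binary
  quadratic form over $\QQ$ that is irreducible over $F$, and that is integral
  with non-zero reduction at each free prime.

  Let $\LL_i$ be the set of primes $\ell\in(B,2B]$ such that $\ell$ splits
  completely in $H$, $\ell\equiv a_i\pmod W$, and $\ell+1$ has no free prime
  factor below $B^\eta$. Put
  \begin{equation*}
    J=\frac{W}{\varphi(W)^2}\cdot\frac{B}{(\log B)^2}.
  \end{equation*}
  Then for all sufficiently large $B$:
  \begin{enumerate}[(a)]
  \item We have $|\LL_i|\le J/\gamma$ for $i=1,2$.
  \item Given sets $\E_1,\E_2$ of size at most $\gamma J$, there are
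    $\ell_i\in\LL_i\setminus\E_i$ such that no free prime divides both
    $\ell_1+1$ and $\ell_2+1$, and such that $Q(\ell_1,\ell_2)$ is divisible
    by at most one free prime that is inert in $F$.
  \end{enumerate}
\end{prop}

The half-dimensional sieve was applied to a quadratic form in two prime
variables by Greaves \cite{Gre}. We combine it with a sieve for $\ell_1+1$ and
$\ell_2+1$, using a vector sieve inequality in the style of \cite{BF}.

We first recall the sieve results that we need. Let $g$ be a multiplicative
function with $0\le g(p)\le10/p$, and with $g(p)=0$ for $p<20$. Let
$2\le u\le D$ and $s=\log D/\log u$. By \emph{sieve weights of level $D$} we
mean numbers $\lambda^\pm_e\in[-1,1]$, supported on the divisors $e\le D$ of
$\prod_{p<u}p$, such that
\begin{equation*}
  \sum_{e\mid r}\lambda_e^-\le\mathbf 1_{r=1}\le\sum_{e\mid r}\lambda_e^+
\end{equation*}
for all divisors $r$ of this product. The fundamental lemma
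\cite[Lemma~6.3]{IK} provides weights with
\begin{equation}\label{eq:fundamental}
  \sum_e\lambda_e^\pm g(e)=\bigl(1+O(\exp(-s))\bigr)\prod_{p<u}(1-g(p)),
\end{equation}
where the constant is absolute. Suppose in addition that
\begin{equation*}
  \prod_{v\le p<w}(1-g(p))^{-1}\le
  \Bigl(\frac{\log w}{\log v}\Bigr)^{1/2}\Bigl(1+\frac{A}{\log v}\Bigr)
\end{equation*}
for a fixed $A$ and all $2\le v<w$. For fixed $1<s\le2$ and large $D$, the
half-dimensional sieve (\cite{Iwa}, \cite[Chapters~11 and~14]{FI10}) then
provides weights with
\begin{equation}\label{eq:half}
  \begin{split}
    \sum_e\lambda_e^-g(e)&\gg\sqrt{s-1}\prod_{p<u}(1-g(p)),\\
    \sum_e\lambda_e^+g(e)&\ll\prod_{p<u}(1-g(p)),
  \end{split}
\end{equation}
again with absolute constants.

Let $\mathcal P$ be the set of primes in $(B,2B]$ that split completely in
$H$. Put $I=(\pi(2B)-\pi(B))/[H:\QQ]$ and
\begin{equation*}
  \Delta(r)=\max_{(c,r)=1}
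  \Bigl|\#\{\ell\in\mathcal P:\ell\equiv c\bmod r\}-\frac I{\varphi(r)}\Bigr|.
\end{equation*}
All moduli below have no prime factor in $S$. By the Bombieri--Vinogradov
theorem of Murty and Murty \cite{MM}, there is $\tau>0$, depending only on $H$,
such that
\begin{equation}\label{eq:MM}
  \sum_{r\le B^\tau}\Delta(r)\ll_AB(\log B)^{-A}\qquad\text{for every }A.
\end{equation}

\begin{lemma}\label{lem:level}
  Let $0<\beta\le\min(\tau/2,1/100)$. For moduli $r_1,r_2,r_3$ with
  $(r_1r_2,r_3)=1$ and invertible classes $c_i$ modulo $r_i$, write the
  number of $(\ell_1,\ell_2)\in\mathcal P^2$ with
  \begin{equation}\label{eq:congruences}
    \ell_1\equiv c_1\bmod r_1,\qquad \ell_2\equiv c_2\bmod r_2,\qquad
    \ell_1\equiv c_3\ell_2\bmod r_3
  \end{equation}
  as $I^2/(\varphi(r_1)\varphi(r_2)\varphi(r_3))+\mathcal R$. Then for every
  $A$,
  \begin{equation*}
    \sum_{r_1,r_2\le B^{3\beta/2}}\ \max_{c_1,c_2}\
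    \sum_{r_3\le B^{1-2\beta}}\ \max_{c_3}|\mathcal R|
    \ll_{A,\beta}B^2(\log B)^{-A}.
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $S_i(\chi)$ be the sum of $\chi(\ell)$ over all $\ell\in\mathcal P$ with
  $\ell\equiv c_i\bmod r_i$. The number of pairs in question is
  \begin{equation*}
    \frac1{\varphi(r_3)}\sum_{\chi\bmod r_3}
    \overline{\chi(c_3)}S_1(\chi)\overline{S_2(\chi)}.
  \end{equation*}
  Since $\ell>r_3$, we may replace each $\chi$ by the primitive character
  that induces it. The sum over $r_3$ is therefore
  \begin{equation*}
    \ll\log B\sum_{\substack{h\le B^{1-2\beta}\\(h,r_1r_2)=1}}
    \frac1{\varphi(h)}\sideset{}{^*}\sum_{\chi\bmod h}
    \Bigl|S_1(\chi)\overline{S_2(\chi)}
    -\frac{\mathbf 1_{h=1}I^2}{\varphi(r_1)\varphi(r_2)}\Bigr|,
  \end{equation*}
  where the star indicates primitive characters. Put $T_0=(\log B)^{A+4}$.

  For $h\le T_0$, we use
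  $S_i(\chi)=\mathbf 1_{h=1}I/\varphi(r_i)+O(h\Delta(r_ih))$ and the trivial
  bound $S_i(\chi)\ll B/\varphi(r_i)$. After summation over $r_1$ and $r_2$,
  these $h$ contribute $O(T_0^2B(\log B)^2\sum_{r\le B^\tau}\Delta(r))$. This
  is acceptable by~\eqref{eq:MM}.

  For $T<h\le2T$ with $T_0\le T\le B^{1-2\beta}$, we apply the large sieve
  \cite[Chapter~7]{IK} in the variable $(\ell-c_i)/r_i$. This is possible
  because $(h,r_i)=1$, and it gives
  \begin{equation*}
    \sum_h\frac1{\varphi(h)}\sideset{}{^*}\sum_{\chi\bmod h}|S_i(\chi)|^2
    \ll\Bigl(T+\frac B{r_iT}\Bigr)\frac B{r_i}\ll\frac{B^2}{r_i^2T_0}.
  \end{equation*}
  We use the Cauchy--Schwarz inequality and sum over $r_1$, $r_2$ and dyadic
  $T$. The total is $O(B^2(\log B)^4/T_0)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}]
  Let $\beta$ be as in Lemma~\ref{lem:level}, and let $s\ge1$. Both will be
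  chosen in terms of $H$ and $S$. Put
  \begin{equation*}
    \eta=\beta/s,\qquad B_0=B^\eta,\qquad B_1=B^{1-4\beta},\qquad M=J/\eta.
  \end{equation*}
  If $p$ is free and inert in $F$, let $\rho(p)\le2$ be the number of roots of
  $Q(x,1)$ in $\FF_p^\times$. Otherwise, put $\rho(p)=0$. The splitting field
  of $Q$ is different from $F$, so
  \begin{equation}\label{eq:dimension}
    \sum_{p<u}\frac{\rho(p)}p=\frac12\log\log u+c+O\Bigl(\frac1{\log u}\Bigr),
  \end{equation}
  with constants depending on $W,F,Q$. Let $V=\prod_{p<B}(1-\rho(p)/p)$.

  Let $\B$ be the set of $(\ell_1,\ell_2)\in\LL_1\times\LL_2$ such that no
  free inert prime below $B_1$ divides $Q(\ell_1,\ell_2)$. Let $\B_p$ be the
  subset on which $p$ divides $Q$, and let $\nu_i(\ell)$ be the number of
  elements of $\B$ with $\ell_i=\ell$. We claim that, if $s$ is large in terms
  of $\beta$, then
  \begin{align}
    |\B|&\gg\sqrt\beta\,M^2V,\label{eq:lower}\\
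    |\LL_i|&\ll M,\qquad\sum_\ell\nu_i(\ell)^2\ll M^3V^2,\label{eq:upper}\\
    |\B_p|&\ll M^2V/p\qquad\text{for inert }p\in[B_1,B^{1+\beta}].
    \label{eq:middle}
  \end{align}
  In these estimates the constants depend only on $H$ and $S$, provided that
  $B$ is large in terms of all the data.

  \medskip
  \noindent\textbf{The lower bound.}
  We sift the pairs in $\mathcal P^2$ with $\ell_i\equiv a_i\bmod W$. For a
  free prime $p<B_1$, let $\Xi_p\subset(\FF_p^\times)^2$ be the union of the
  $\rho(p)$ lines $\ell_1=c\ell_2$ given by the roots $c$, together with the
  lines $\ell_1=-1$ and $\ell_2=-1$ if $p<B_0$. Put $g(p)=|\Xi_p|/(p-1)^2$,
  and $g(p)=0$ at all other primes. Then $\B$ consists of the pairs that avoid
  every $\Xi_p$. By Mertens' theorem and~\eqref{eq:dimension},
  \begin{equation}\label{eq:mainterm}
    \frac{I^2}{\varphi(W)^2}\prod_{p<B_1}(1-g(p))\asymp M^2V.
  \end{equation}

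  Let $\sigma_0$ be the indicator function of the pairs that avoid $\Xi_p$ for
  all $p<B_0$. Define $\sigma_1$ likewise for $B_0\le p<B_1$. The
  weights~\eqref{eq:fundamental} of level $B^\beta$ give bounds
  $\sigma_0^-\le\sigma_0\le\sigma_0^+$. By~\eqref{eq:dimension}, we may use
  the weights~\eqref{eq:half} of level $B^{1-3\beta}$ for the remaining
  primes, and these give $\sigma_1^-\le\sigma_1\le\sigma_1^+$. We have
  \begin{equation*}
    \sigma_0\sigma_1\ge
    \sigma_0^+\sigma_1^--(\sigma_0^+-\sigma_0^-)\sigma_1^+ .
  \end{equation*}
  Sum this over all pairs. The two sieves involve disjoint sets of primes, so
  the main terms factor. As $(1-3\beta)/(1-4\beta)\in[1+\beta,2]$, the
  resulting main term is at least $c_0\sqrt\beta-O(\exp(-s))$ times the left
  hand side of~\eqref{eq:mainterm}, where $c_0>0$ is absolute.

  To bound the remainder, write the indicator function of $\Xi_p$, by
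  inclusion-exclusion, as a signed sum of at most $15$ indicator functions of
  lines and points. After multiplying out, each term is a system of the
  form~\eqref{eq:congruences}. Here $r_3\le B^{1-2\beta}$ is the product of
  the primes at which a line $\ell_1=c\ell_2$ is chosen, while
  $r_1,r_2\le WB^\beta$ account for $W$ and for the other choices. Hence the
  remainder is
  \begin{equation*}
    \ll\sum_{r_1,r_2}15^{\omega(r_1r_2)}\max_{c_1,c_2}
    \sum_{r_3}2^{\omega(r_3)}\max_{c_3}|\mathcal R|.
  \end{equation*}
  Counting integers instead of primes shows that
  $\mathcal R\ll B^2/(\varphi(r_1)\varphi(r_2)\varphi(r_3))$. By this bound,
  the Cauchy--Schwarz inequality and Lemma~\ref{lem:level}, the remainder is
  $O(B^2(\log B)^{-A})$ for every $A$. This proves~\eqref{eq:lower}.

  \medskip
  \noindent\textbf{The upper bounds.}
  We now sift vectors of $r\le3$ integers in $(B,2B]$, lying in the
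  prescribed classes modulo $W$, by the free primes $p<B^{1/100}$. For each
  coordinate $m$, we remove the hyperplane $m=0$, and also $m=-1$ if $p<B_0$.
  For each pair of coordinates that is to lie in $\B$, we remove the $\rho(p)$
  hyperplanes given by $Q$. For $\LL_i$, $\B_p$ and $\sum\nu_i(\ell)^2$ we
  have $r=1,2,3$ respectively, and there are $r-1$ such pairs.

  There are at most ten hyperplanes. They are distinct, so they overlap in
  density $O(p^{-2})$. The weights~\eqref{eq:fundamental} of level $B^{1/10}$
  therefore give a main term
  \begin{equation*}
    \ll\Bigl(\frac BW\Bigr)^r
    \Bigl(\frac{W^2}{\varphi(W)^2\log B\log B_0}\Bigr)^rV^{r-1}=M^rV^{r-1}.
  \end{equation*}
  The remainder is $O(B^{r-1+4/10})$. This proves~\eqref{eq:upper}.

  For~\eqref{eq:middle}, note that apart from the pair $(p,p)$, the set $\B_p$
  lies in at most two lattices $\Gamma\subset\ZZ^2$ of index $p$ on which $p$
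  divides $Q$. As $Q$ is irreducible, the non-zero vectors of $\Gamma$ have
  length $\gg_Q\sqrt p$. Hence $\Gamma$ has a basis of vectors of length
  $O_Q(\sqrt p)$. For $e\le B^{1/10}$, the number of points of $\Gamma$ in
  $(B,2B]^2$ that lie in a given class modulo $We$ is thus
  \begin{equation*}
    \frac{B^2}{pW^2e^2}+O_Q\Bigl(\frac B{\sqrt p}\Bigr).
  \end{equation*}
  The same sieve, applied in $\Gamma$, has main term $O(M^2V/p)$. Its
  remainder is $O_Q(B^{13/10}/\sqrt p)$, which is negligible for
  $p\le B^{1+\beta}$. This proves~\eqref{eq:middle}.

  \medskip
  \noindent\textbf{Conclusion.}
  We discard three kinds of pairs from $\B$. First, the sets $\B_p$
  in~\eqref{eq:middle} contain $O(\beta M^2V)$ pairs in total. Second, by
  \eqref{eq:upper} and the Cauchy--Schwarz inequality, there are
  $O(\sqrt\gamma M^2V)$ pairs with $\ell_i\in\E_i$ for some $i$. Third, a free
  prime dividing both $\ell_1+1$ and $\ell_2+1$ is at least $B_0$, so there
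  are $O(B^2/B_0)$ pairs with such a prime.

  Choose $\beta$ small, then $s$ large, then $\gamma$ small. Then~(a) holds,
  and by~\eqref{eq:lower} some pair is left. For this pair, every free inert
  prime dividing $Q(\ell_1,\ell_2)$ exceeds $B^{1+\beta}$. The numerator of
  $Q(\ell_1,\ell_2)$ is non-zero and $O_Q(B^2)$, so there is at most one such
  prime.
\end{proof}

\section{Two quadratic polynomials represented by norms}\label{sec:main}

We return to the variety $X$ defined by~\eqref{eq:X}. Write $K=L[\sqrt d]$ and
$P(t)=(t-b)^2-\delta$, with $b\in L$ and $d,\delta\in L^\times$. Put
$\zeta=y+z\sqrt d$ and $x=t-b-y$. In the coordinates $t\in\QQ$ and $x,z\in L$,
the equation of $X$ becomes
\begin{equation}\label{eq:parabola}
  dz^2=x^2-2(t-b)x+\delta .
\end{equation}

Let $L_i$ run through the one or two field factors of $L$. Over $L_i$,
equation~\eqref{eq:parabola} defines a smooth quadric surface, and $d\delta$
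is a square along its divisor $x=0$. Hence the quaternion algebra
$(x,d\delta)$ is unramified on it; compare \cite{CTX}. Pulling back to
$X_{L_i}$, we obtain classes
\begin{equation*}
  \A_i=\Cor_{L_i/\QQ}(x,d\delta)\in\Br_1(X).
\end{equation*}

Fix a real number larger than all real roots of $P(t)P'(t)$. Let
$C_+\subset X(\RR)$ be the set where $t$ exceeds this number and $\zeta$ is
positive at all real places of $K$. This set is connected, and $C_+$ is stable
under multiplication of $\zeta$ by totally positive elements of relative
norm~$1$.

\begin{theorem}\label{thm:explicit}
  Let $(\xi_v)\in C_+\times X(\Af)$ be orthogonal to the classes $\A_i$. Then
  every neighbourhood of $(\xi_p)$ in $X(\Af)$ contains points of
  $X(\QQ)\cap C_+$ with arbitrarily large $t$.
\end{theorem}

\begin{proof}
  Write $L_p=L\otimes\QQ_p$, and let $\OO_p$ be its maximal order. Fix
  $\theta\in L^\times$ with $\theta'=-\theta$. We identify $L$ with $\QQ^2$
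  through the basis $1,\theta$, and we put
  $\lambda(\alpha)=(\alpha-\alpha')/\theta$. This is a linear form on $L$ with
  kernel $\QQ$.

  \medskip
  \noindent\textbf{Step 1: the local data.}
  Let $S$ be a finite set of primes, containing those below $20$, outside
  which $b$ is integral and $\theta$, $d$, $\delta$ and $\Res(P,P')$ are
  units. After enlarging $S$, we may assume that the given neighbourhood is
  $\prod_p\Omega_p$, where each $\Omega_p$ is compact and open, and where
  $\Omega_p$ is the set of points with integral coordinates for $p\notin S$.

  The invariants of $\A_i$ are locally constant. We may therefore move the
  points $\xi_v$ so that their coordinates $x_v$ and $z_v$ are invertible. In
  $C_+$, we may also arrange that $dx_\infty<0$ at every real place of $L$.
  For this, take $t$ large, with $y=0$ where $d<0$ and $y>t-b$ where $d>0$.

  At a finite place $w$ of $L$ not above $S$, we have $(x_w,d\delta)_w=1$.
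  Indeed, either $x_w$ is a unit, or~\eqref{eq:parabola} shows that $d\delta$
  is a square. So the orthogonality hypothesis reads
  \begin{equation}\label{eq:orthogonal}
    \prod_{w}(x_w,d\delta)_w=1\qquad\text{for each }L_i,
  \end{equation}
  where $w$ runs through the places of $L_i$ above $S\cup\{\infty\}$.

  Choose a positive multiple $\ff$ of $8$, whose set of prime factors is $S$,
  such that for every $p\in S$:
  \begin{enumerate}[(i)]
  \item each element of $x_p(1+\ff\OO_p)$ is the $x$-coordinate of a point of
    $\Omega_p$;
  \item $\Omega_p$ is stable under multiplication of $\zeta$ by elements of
    relative norm $1$ that are congruent to $1$ modulo $\ff$ at $p$.
  \end{enumerate}
  Condition (i) can be met, with $t$ unchanged, because $z_p$ is invertible.

  Let $H$ be the smallest Galois extension of $\QQ$ that contains the
  $\ff$-th roots of unity, the roots of $P(t)P'(t)$, and the narrow ray class
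  fields modulo $\ff$ of the factors of $K$. It is unramified outside $S$. Let
  $\eta$ and $\gamma$ be given by Proposition~\ref{prop:sieve}, and fix
  integers
  \begin{equation}\label{eq:n}
    k>1/\eta,\qquad n\ge4k^2/\gamma^2 .
  \end{equation}

  \medskip
  \noindent\textbf{Step 2: a family of Pell equations.}
  For $\mu\in L^\times$ and $\mm=(m_1,m_2)$, put
  \begin{equation*}
    A(\mm)=\mu m_1^2+2bm_1m_2+\frac\delta\mu m_2^2,\qquad
    Q(\mm)=\lambda(A(\mm)),\qquad q(z)=\lambda\Bigl(\frac{dz^2}\mu\Bigr).
  \end{equation*}
  Then $Q$ and $q$ are binary quadratic forms over $\QQ$. Suppose that
  $q(z)=Q(\mm)$ and $m_1m_2\ne0$. Then
  \begin{equation}\label{eq:t}
    t=\frac{A(\mm)-dz^2/\mu}{2m_1m_2}
  \end{equation}
  is fixed by the involution, and
  \begin{equation*}
    \Phi(\mm,z)=(t,\ \mu m_1/m_2,\ z/m_2)
  \end{equation*}
  is a solution of~\eqref{eq:parabola}. Conversely, every point of $X$ with
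  $x=\mu m_1/m_2$ arises in this way. The same holds over $\QQ_p$.

  The determinant of $q$ is $-4N_{L/\QQ}(d/\mu)$, so $q$ has splitting field
  \begin{equation*}
    F=\QQ\bigl(\sqrt{N_{L/\QQ}(d\mu)}\bigr).
  \end{equation*}
  With $\kappa=\mu'/\mu$, we have $\theta^2\disc(Q)=4D(\kappa)/\kappa$, where
  \begin{equation*}
    D(\kappa)=\delta\kappa^2+\bigl((b-b')^2-\delta-\delta'\bigr)\kappa+\delta'.
  \end{equation*}
  The discriminant of $D$ is $\Res(P,P')$. Fix a prime $p_0\notin S$ that
  splits in $L$ and at which this resultant is a square. Identify $L_{p_0}$
  with $\QQ_{p_0}\times\QQ_{p_0}$. Then $D$ has a simple non-zero root modulo
  $p_0$, so there is $\kappa_0\in\ZZ_{p_0}^\times$ such that
  \begin{equation}\label{eq:p0}
    v_{p_0}(\disc Q)=1
  \end{equation}
  whenever $\mu$ is close to $(1,\kappa_0)$ in $L_{p_0}$.

  \medskip
  \noindent\textbf{Step 3: the choice of $\mu$.}
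  We apply Dirichlet's theorem for ray classes in each $L_i$. It gives
  $\mu\in L^\times$ with the following properties:
  \begin{itemize}
  \item $\mu\in x_p(1+\ff\OO_p)$ for $p\in S$, and $\mu$ is close to
    $(1,\kappa_0)$ at $p_0$;
  \item $d\mu<0$ at each real place of $L$;
  \item in each $L_i$, the element $\mu$ is a unit outside $S$, except at one
    prime $w_i$ of degree one, where it is a uniformizer.
  \end{itemize}
  The rational primes below the $w_i$ can be taken distinct and arbitrarily
  large. Let $\Lambda$ be the set of them, and let $\Sigma=S\cup\Lambda$. The
  quotient $\mu/x_w$ is a square at all places above $S\cup\{\infty\}$. By
  \eqref{eq:orthogonal} and Hilbert reciprocity, $d\delta$ is therefore a
  square at each $w_i$.

  We record some consequences. The number $N_{L/\QQ}(d\mu)$ is a positive
  $S$-unit times $\prod_{p\in\Lambda}p$. Hence $F$ is a real quadratic field,
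  ramified at the primes of $\Lambda$, and $q$ has integral coefficients and
  unit discriminant outside $\Sigma$. By~\eqref{eq:p0}, the splitting field
  $E$ of $Q$ ramifies at $p_0\notin\Sigma$. In particular, $Q$ is irreducible
  over $F$.

  For $p\notin\Sigma$, the form $Q$ is $p$-integral and non-zero modulo $p$.
  Otherwise $\mu$, $b$ and $\delta$ would be congruent to their conjugates,
  and $p$ would divide $\Res(P,P')$. For $p\in\Lambda$, we have
  \begin{equation}\label{eq:coefficients}
    v_p(Q(1,0))=0,\qquad v_p(Q(0,1))=-1.
  \end{equation}

  For $p\in\Sigma$, consider the set
  \begin{equation*}
    \Theta_p=\{(\mm,z)\in(\ZZ_p^\times)^2\times L_p:
    q(z)=Q(\mm),\ \Phi(\mm,z)\in\Omega_p\}.
  \end{equation*}
  It has a point above every $\mm\in(\ZZ_p^\times)^2$ with
  $m_1\equiv m_2\equiv1\bmod\ff\ZZ_p$. For $p\in S$, this follows from (i).
  For $p\in\Lambda$, we must find an integral solution of~\eqref{eq:parabola}
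  with $x=\mu m_1/m_2$. There are two places above $p$. At one of them $x$ is
  a unit; there we put $z=0$, which determines $t\in\ZZ_p$. At the other, the
  right hand side of~\eqref{eq:parabola} is then congruent to $\delta$. Since
  $d\delta$ is a square there, we can solve for $z$.

  The set $\Theta_p$ is compact and open in the quadric $q(z)=Q(\mm)$. It is
  therefore stable under a compact open subgroup $U_p$ of $G(\QQ_p)$, where
  $G=\SO(q)$. A suitable power $\epsilon$ of a fundamental unit of $F$ has
  norm $1$, lies in $U_p$ for $p\in\Sigma$, and lies in $G(\ZZ_p)$ for all
  other $p$.

  \medskip
  \noindent\textbf{Step 4: the choice of the primes.}
  We carry out Step~3 a total of $n$ times, and we mark the resulting objects
  by $j=1,\dots,n$. We take the sets $\Lambda_j$ pairwise disjoint, consisting
  of primes larger than $4n+3$. We also take the primes of $\Lambda_j$ so
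  large that $Q_{j'}(1,0)$ and $Q_{j'}(0,1)$ are units at them for $j'<j$.
  The fields $F_j$ are then distinct. By~\eqref{eq:coefficients}, the
  irreducible forms $Q_j$ are pairwise non-proportional, hence pairwise
  coprime.

  Let $\Pi_j$ be given by Lemma~\ref{lem:class}, for $q_j$, $\Sigma_j$, $E_j$
  and the groups $U_{p,j}$. We choose these sets disjoint from each other and
  from all $\Sigma_{j'}$. We also choose them so that all $Q_{j'}(1,0)$,
  $Q_{j'}(0,1)$ and $\Res(Q_{j'},Q_{j''})$, for $j'\ne j''$, are units at
  their primes. Let $W$ be the product of the primes in all the sets
  $\Lambda_j$ and $\Pi_j$.

  There are integers $a_1,a_2$, not congruent to $0$ or $-1$ modulo any prime
  dividing $W$, such that for each $j$:
  \begin{itemize}
  \item $Q_j(a_1,a_2)$ is divisible by each prime in $\Pi_j$;
  \item $Q_j(a_1,a_2)$ is a unit at each prime that divides $W$ and is not in
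    $\Lambda_j\cup\Pi_j$;
  \item $\prod_{p\in\Lambda_j}\bigl(\frac{a_i}p\bigr)=-1$ for $i=1,2$.
  \end{itemize}
  Indeed, modulo $p\in\Pi_j$, the form $Q_j$ has a zero with non-zero
  coordinates. We scale it so that neither coordinate is $-1$, and no other
  $Q_{j'}$ vanishes there. Modulo $p\in\Lambda_j$, we prescribe the Legendre
  symbols and fix $a_2$. This leaves at least $(p-3)/2>2n$ choices for $a_1$,
  and each other $Q_{j'}$ excludes at most two of them.

  Let $B$ be large, and let $\LL_1,\LL_2$ be as in
  Proposition~\ref{prop:sieve}. These sets do not depend on $j$. Each
  $\ell\in\LL_i$ is congruent to $1$ modulo $\ff$. Hence all prime factors of
  $(\ell+1)/2$ are free, and so they are at least $B^\eta$. By quadratic
  reciprocity, $\ell$ is inert in every $F_j$.

  We can thus apply Lemma~\ref{lem:artin} to $\LL_1$ and to $\LL_2$. By
  Proposition~\ref{prop:sieve}(a) and~\eqref{eq:n}, the sizes of the $2n$
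  exceptional sets add up to at most $2k^2J/\gamma+o(J)\le n\gamma J$. Hence
  there is an index $j$ for which both exceptional sets have at most
  $\gamma J$ elements. We fix this $j$ and drop it from the notation.
  Proposition~\ref{prop:sieve}(b) now gives
  $\mm=(\ell_1,\ell_2)\in\LL_1\times\LL_2$ such that:
  \begin{enumerate}[(1)]
  \item $(\ell_1+1)/2$ and $(\ell_2+1)/2$ are odd and coprime;
  \item $\epsilon$ generates $G(\FF_{\ell_i})/\{\pm1\}$ for $i=1,2$;
  \item at most one prime outside $\Sigma$ that is inert in $F$ divides
    $Q(\mm)$.
  \end{enumerate}
  For (3), we also use the choice of $a_1,a_2$ and the fact that the primes of
  $\Pi$ split in $F$.

  \medskip
  \noindent\textbf{Step 5: removing the denominators.}
  The equation $q(z)=Q(\mm)$ is soluble over $\RR$, since $q$ is indefinite.
  It is soluble over $\QQ_p$ for $p\in\Sigma$ by Step~3, and for all other $p$
  with at most one exception by (3). By Hilbert reciprocity and the
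  Hasse--Minkowski theorem, it is soluble over $\QQ$. The primes of $\Pi$
  divide $Q(\mm)$. So Lemma~\ref{lem:class} gives a solution
  $z\in\ZZ_\Sigma^2$ with $(\mm,z)\in\Theta_p$ for all $p\in\Sigma$.

  For $e\in\ZZ$, let $z_e$ be the image of $z$ under $\epsilon^e\in G(\QQ)$.
  The rational point $\Phi(\mm,z_e)$ lies in $\Omega_p$ for all
  $p\ne\ell_1,\ell_2$.

  Since $\ell_i$ splits completely in $H$, both $d$ and $\delta$ are squares
  in $\OO_{\ell_i}^\times$. Now $\mu A(\mm)$ is congruent to $\delta\ell_2^2$
  modulo $\ell_1$, and to $\mu^2\ell_1^2$ modulo $\ell_2$. Hence there are
  $u_i\in\OO_{\ell_i}^\times$ with $du_i^2/\mu=A(\mm)$, and these satisfy
  $q(u_i)=Q(\mm)$. For large $B$, the number $Q(\mm)$ is a unit at $\ell_1$
  and $\ell_2$, because $Q(1,0)Q(0,1)\ne0$. Therefore $z$ and $u_i$ lie in the
  same $G(\FF_{\ell_i})$-orbit modulo $\ell_i$. By (1), (2) and the Chinese
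  remainder theorem, there is a residue class of exponents $e$ for which
  \begin{equation*}
    z_e\equiv\pm u_1\bmod\ell_1,\qquad z_e\equiv\pm u_2\bmod\ell_2 .
  \end{equation*}
  For these $e$, the numerator in~\eqref{eq:t} is divisible by
  $\ell_1\ell_2$. Thus $t$ is integral at $\ell_1$ and $\ell_2$, and
  $\Phi(\mm,z_e)$ lies in $\Omega_p$ for all $p\ne\ell_2$.

  Within this class of exponents, $t$ takes arbitrarily large positive values.
  If $L\otimes\RR=\RR\times\RR$, this holds because $-d/\mu$ is totally
  positive and $z_e$ is unbounded. If $L\otimes\RR=\CC$, write
  $\sqrt{d/\mu}\,z_e=u+v\sqrt{-1}$ with $u,v\in\RR$. Then $q$ is a multiple of
  $uv$, so $uv$ is a non-zero constant, and $\epsilon$ multiplies $u$ and $v$
  by reciprocal factors different from $\pm1$. In one of the two directions
  $e\to\pm\infty$, the real part $v^2-u^2$ of $-dz_e^2/\mu$ tends to
  $+\infty$. In both cases $x$ is fixed and $y=t-b-x$, so the point lies in
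  $C_+$ once $t$ is large.

  It remains to make $\zeta$ integral at $\ell_2$. The primes of $K$ above
  $\ell_2$ form pairs $\mathfrak l\ne\overline{\mathfrak l}$ of conjugates
  over $L$. By the choice of $H$, the ideal $\mathfrak l$ has a totally
  positive generator $\varpi\equiv1\bmod\ff$. For each pair, multiply $\zeta$
  by $(\overline\varpi/\varpi)^{v_{\mathfrak l}(\zeta)}$. Afterwards $\zeta$
  is a unit at $\mathfrak l$. Since $P(t)$ is integral at $\ell_2$, it is also
  integral at $\overline{\mathfrak l}$. This operation does not change $t$. It
  preserves $C_+$, and it preserves $\Omega_p$ for all $p\ne\ell_2$, by (ii)
  if $p\in S$. The resulting point lies in $C_+$ and in every $\Omega_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $C$ be a non-compact component of $X(\RR)$. We first check that $t$ is
  unbounded on $C$. If $d$ is negative at two real places of $L$, then $t$ is
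  proper on $X(\RR)$, and this is clear. Otherwise, $X(\RR)$ is given by one
  complex equation $uv=P(t)$, or by a real equation $u_1v_1=P_1(t)$ together
  with $u_2v_2=P_2(t)$ or $u_2^2+v_2^2=P_2(t)$. The set where $P_2(t)\ge0$ is
  a union of half-lines. So in each case, every point can be joined to points
  with $|t|$ arbitrarily large.

  Replacing $t$ by $-t$ if necessary, we may assume that $C$ contains points
  with $t$ large and positive. By weak approximation in $K$, there is an
  element $\alpha/\overline\alpha$ of relative norm $1$ that has the same
  signs as $\zeta$ at such a point. Multiplication of $\zeta$ by this element
  is an automorphism of $X$, and it takes $C$ to the component containing
  $C_+$. The Brauer--Manin pairing is constant on real components, so the
  result follows from Theorem~\ref{thm:explicit}.
\end{proof}

\begin{cor}\label{cor:irreducible}
  Let $P_1,P_2\in\ZZ[t]$ be distinct monic irreducible quadratic polynomials,
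  and let $K_1,K_2$ be quadratic fields. Suppose that for each prime $p$ there
  is $t_p\in\ZZ_p$ such that $P_i(t_p)$ is a norm from $K_i\otimes\QQ_p$ for
  $i=1,2$. Then there are infinitely many positive integers $t$, as close to
  $t_p$ as we wish at finitely many $p$, such that $P_i(t)$ is a norm from
  $K_i$ for $i=1,2$.
\end{cor}

\begin{proof}
  At all sufficiently large primes, we may change $t_p$ so that both
  $P_i(t_p)$ are units. Then the $t_p$ come from a point of
  $C_+\times X(\Af)$. Write $d=(d_1,d_2)$ and $\delta=(\delta_1,\delta_2)$.

  If this point is not orthogonal to $\A_i$, then neither $d_i\delta_i$ nor
  $\delta_i$ is a square. Choose a large prime $p$ at which $d_i$ is a square
  and $\delta_i$ is not. At $p$, replace the $i$-th component of $\zeta$ by
  $(p^{-1},pP_i(t_p))\in K_i\otimes\QQ_p$. The $i$-th component of $x$ now has
  valuation $-1$, so the local invariant of $\A_i$ changes from $0$ to $1/2$.
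  Neither $t_p$ nor the other class is affected. Now apply
  Theorem~\ref{thm:explicit}.
\end{proof}

\section{Ch\^atelet surfaces and shifted values of forms}
\label{sec:applications}

The surface in Theorem~\ref{thm:chatelet} is a quotient of $X$ by a torus,
while the variety in Theorem~\ref{thm:shifts} maps to $X$. For the first, we
use the descent theory of Colliot-Th\'el\`ene and Sansuc \cite{CTS}, as it is
applied to norm equations in \cite{DSW} and \cite{DW}.

\begin{proof}[Proof of Theorem~\ref{thm:chatelet}]
  Let $Y$ be the surface~\eqref{eq:Y}. Put $K_0=\QQ(\sqrt a)$ and
  $K=L\otimes K_0$. Let $T$ be the torus of pairs
  $(\alpha,\beta)\in L^\times\times K_0^\times$ with
  $N_{L/\QQ}(\alpha)=N_{K_0/\QQ}(\beta)$. The two relative norms give an exact
  sequence of tori
  \begin{equation*}
    1\to T_0\to R_{K/\QQ}\Gm\to T\to1.
  \end{equation*}
  The map $X\to Y$ given by $(t,\zeta)\mapsto(t,N_{K/K_0}(\zeta))$ is a torsor
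  under $T_0$. Indeed, over $\Qbar$ it sends a solution of $u_1v_1=P(t)$,
  $u_2v_2=P'(t)$ to $(t,u_1u_2,v_1v_2)$. It is trivialized by $u_1$ where
  $P(t)\ne0$, and by $u_2$ where $P'(t)\ne0$. By Hilbert's Theorem~90, its
  twists come from points $(\alpha,\beta)\in T(\QQ)$, and their total spaces
  are
  \begin{equation*}
    X^\alpha:\quad P(t)=\alpha N_{K/L}(\zeta).
  \end{equation*}

  Let $C$ be a non-compact component of $Y(\RR)$, and take a point of
  $C\times Y(\Af)$ that is orthogonal to $\Br_1(Y)$. As before, $t$ is
  unbounded on $C$. We may therefore assume that $|t|$ is large at the real
  place.

  All units on $Y_\Qbar$ are constant, and its Picard group is free of finite
  rank \cite[Proposition~2]{DSW}. Hence our adelic point lifts to an adelic
  point of a universal torsor $\T\to Y$ \cite[Theorem~3]{Sko}. Pushing $\T$
  forward along the dual of the type of $X\to Y$ gives a $T_0$-torsor of the
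  same type. So there is a $Y$-morphism from $\T$ to some $X^\alpha$. Moreover
  $\T_\Qbar$ has constant units and trivial Picard group
  \cite[Proposition~2.1.1]{CTS}, so $\Br_1(\T)$ consists of constant classes.
  Our point therefore lifts to an adelic point of $X^\alpha$ that is
  orthogonal to $\Br_1(X^\alpha)$. Its real part lies in a non-compact
  component, which maps into $C$.

  By Theorem~\ref{thm:main}, it suffices to show that $X^\alpha\cong X$. This
  holds if $\alpha$ is a norm from $K$. By Hasse's norm theorem, we must check
  that $(\alpha,a)_w=1$ for all places $w$ of $L$. For each place $v$ of
  $\QQ$, we have
  \begin{equation*}
    \prod_{w\mid v}(\alpha,a)_w=(N_{L/\QQ}(\alpha),a)_v=1 .
  \end{equation*}
  So only the places $v$ that split in $L$ matter, and it is enough to treat
  one $w$ above each of them. If $v$ is real, then $P(t_v)>0$, and
  $(\alpha,a)_w=(P(t_v),a)_w=1$. If $v$ divides $2a\Res(P,P')$, then $a$ is a
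  local square by assumption. At any other $v$, there is $w\mid v$ at which
  $P(t_v)$ has even valuation. Indeed, this holds at both places if
  $t_v\notin\ZZ_v$, and otherwise $P(t_v)$ is a unit at one of them. Since
  $v\nmid2a$, we again get $(\alpha,a)_w=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shifts}]
  Let $Z$ be the variety over $\QQ$ defined by~\eqref{eq:Z}. It is smooth,
  because at most one $t+h_j$ vanishes at any point. Take a solution
  $(t_p,\mathbf u_{1,p},\dots,\mathbf u_{4,p})$ in $\ZZ_p$ for each $p$. After
  a small perturbation, all $t_p+h_j$ are non-zero. Let $S$ be a finite set
  containing $2$, the primes at which we want to approximate, and the primes
  dividing the discriminants of the $f_j$ or the differences of the $h_j$.

  For each $j$, apply Lemma~\ref{lem:class} to $f_j$, with $\Sigma=S$, $E=\QQ$
  and small groups $U_p\subset\GL_2(\ZZ_p)$. We obtain pairwise disjoint sets
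  $\Pi_j$ of primes outside $S$. For $p\in\Pi_j$, we replace the local
  solution by one with $t_p=p-h_j$. This is possible since $f_j$ splits at $p$
  and the other three shifts are units.

  Over $\QQ$, we can write $f_1=c_1N_{K_1/\QQ}$ and $f_3=c_2N_{K_2/\QQ}$, with
  $K_i=\QQ(\sqrt{d_i})$ and $c_i>0$. Let $w_j$ be the field element
  corresponding to $(u_j,v_j)$. Consider $X$ for $K=K_1\times K_2$ and
  \begin{equation*}
    P_1(t)=(t+h_1)(t+h_2),\qquad P_2(t)=(t+h_3)(t+h_4).
  \end{equation*}
  Then $\zeta=(c_1w_1w_2,c_2w_3w_4)$ defines a dominant morphism $Z\to X$. In
  the first component of~\eqref{eq:parabola}, we have $\delta=r^2$ with
  $b+r=-h_1$, and hence
  \begin{equation}\label{eq:split}
    2x(t+h_1)=(x-r)^2-d_1z^2 .
  \end{equation}
  It follows that $\A_1=(2(t+h_1),d_1)$, which pulls back to the constant
  class $(2c_1,d_1)$ on $Z$. In the same way, $\A_2$ becomes constant. Choose
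  a real point of $Z$ that maps into $C_+$. The resulting adelic point of $X$
  is orthogonal to $\A_1$ and $\A_2$.

  Theorem~\ref{thm:explicit} gives an arbitrarily large integer $t$, close to
  $t_p$ for $p\in S\cup\bigcup_j\Pi_j$, such that $P_i(t)$ is a norm from
  $K_i$ for $i=1,2$. For $p\in S$, the form $f_j$ represents $t+h_j$ by a
  scalar multiple of $\mathbf u_{j,p}$, with the scalar close to $1$. Let
  $p\notin S$ be inert in the splitting field of $f_j$. It divides at most one
  of the shifts, and it divides the corresponding $P_i(t)$ to an even power.
  Hence $v_p(t+h_j)$ is even. So $f_j$ represents $t+h_j>0$ over every
  completion of $\QQ$, and therefore over $\QQ$. Since $t+h_j$ is divisible by
  the primes of $\Pi_j$, Lemma~\ref{lem:class} gives a representation over
  $\ZZ$ that is close to $\mathbf u_{j,p}$ for all $p\in S$.
\end{proof}

\section{Failure of the integral Hasse principle}\label{sec:example}

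We end by showing that the classes $\A_i$ in Theorem~\ref{thm:explicit} can
rule out integral points, even if each of the two equations has some.

\begin{example}
  Consider the system
  \begin{equation*}
    (t+5)(t-7)=y_1^2-3z_1^2,\qquad t^2+1=y_2^2-24z_2^2 .
  \end{equation*}
  The first equation has an integer solution with $t=7$, and the second has
  one with $t=0$.

  The system has real solutions with $t$ arbitrarily large, and it has
  solutions in every $\ZZ_p$. For $p=2,3$, take $t=0$ and $z_1=2$; then
  $y_1^2=-23$ is soluble because $-23\equiv1\pmod{24}$. For $p\ge5$, choose
  $t$ so that both left hand sides are units.

  However, there is no solution in $\ZZ$. The second equation, read modulo $3$
  and modulo $8$, forces $12\mid t$. Then $t+5\equiv5\pmod{12}$, so some prime
  $p\equiv\pm5\pmod{12}$ divides $t+5$ to an odd power. This prime is inert in
  $\QQ(\sqrt3)$ and does not divide $t-7$, which contradicts the first
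  equation.

  In terms of the Brauer group, the class $(t+5,3)$ has invariant $1/2$ on the
  $\ZZ_3$-points, and invariant $0$ on the real points and on the
  $\ZZ_p$-points for $p\ne3$. By~\eqref{eq:split}, it differs from $\A_1$ by a
  constant.
\end{example}

\end{document}
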